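\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\cM{{\mathcal M}}
\newcommand\cC{{\mathcal C}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\gfrak{{\mathfrak g}}
\newcommand\End{\operatorname{End}}
\newcommand\Hg{\operatorname{Hg}}
\newcommand\Mon{\operatorname{Mon}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\rk{\operatorname{rk}}
\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Deforming a curve inside a Hodge locus}
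\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be an irreducible subvariety of dimension at least $\lfloor 3g/2\rfloor$ of the moduli space of complex curves of genus $g$, and let $C$ be a very general member of $Z$. We prove that if $C$ covers no other curve of positive genus, then its Jacobian has endomorphism ring $\ZZ$ and the monodromy of $Z$ is Zariski dense in the symplectic group. Otherwise $C$ has a largest such quotient, and the same holds for its Prym variety. In particular, every Hodge locus in this range of dimensions is a Hurwitz locus. A key step is that curves of genus $g$ on abelian varieties of dimension $a<g$ have at most $g+a-1$ moduli, a bound which is sharp for $a=2$ and for all $a>g/2$.
\end{abstract}

\maketitle

\section{Statement of the main results}
All varieties are defined over $\CC$, and curves are smooth, projective and connected unless they are given as images of such curves. Let $C$ be a curve of genus $g\ge 2$. The multiplication map $\sym^2H^0(C,\Omega_C)\to H^0(C,\Omega_C^{\otimes 2})$ is the codifferential of the period map, and its kernel consists of the quadrics through the canonical curve. Boggi and Looijenga \cite{BL1} studied the deformations of $C$ inside such a quadric, with a view to topological applications. In \cite{BL2} they proved that a very general Galois cover of a curve of genus at least $3$ has only those endomorphisms of its Jacobian which come from the covering group. We consider the converse problem: if a family of curves has extra endomorphisms, extra Hodge classes or small monodromy, must a covering be responsible? We show that this is so for every family with at least $\lfloor 3g/2\rfloor$ moduli.

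We use the following terminology. A \emph{proper quotient} of $C$ is a map $\pi\colon C\to D$ of degree at least $2$ onto a curve of positive genus. Its \emph{Prym variety} is the identity component of the kernel of $JC\to JD$. We write $\Hg(A)$ for the Hodge group (special Mumford--Tate group) of an abelian variety $A$. Let $Z\subset\cM_g$ be an irreducible closed subvariety with very general member $C$. Then $\Mon(Z)\subset\Sp(H^1(C,\QQ))$ denotes the identity component of the Zariski closure of the monodromy group of a family of curves dominating $Z$ generically finitely. We call $Z$ a \emph{Hodge locus} if $\dim\Hg(JC)$ increases whenever $Z$ is replaced by a strictly larger irreducible subvariety. For genus one, $\cM_1$ is the $j$-line.

\begin{theorem}\label{main}
Let $Z\subset\cM_g$ be irreducible of dimension at least $\lfloor 3g/2\rfloor$ and let $C$ be a very general member of $Z$.
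\begin{enumerate}
\item If $C$ has no proper quotient, then $\End(JC)=\ZZ$ and
\[
\Mon(Z)=\Hg(JC)=\Sp(H^1(C,\QQ)).
\]
\item Otherwise $C$ has a proper quotient $\pi\colon C\to D$ through which all others factor. The genus $h$ of $D$ is less than $g/2$, the Prym variety $P$ of $\pi$ has $\End(P)=\ZZ$, and
\[
\Hg(JC)=\Hg(JD)\times\Sp(H^1(P,\QQ)),\qquad \Mon(Z)\supset\Sp(H^1(P,\QQ)).
\]
\item If $Z\neq\cM_g$ is a Hodge locus, then there are $d\ge2$, $1\le h<g/2$ and a Hodge locus $Y\subseteq\cM_h$ such that $Z$ is the closure of the image of an irreducible component of the space of degree $d$ covers of the curves in $Y$.
\end{enumerate}
\end{theorem}

The proof also bounds the number of moduli of curves on abelian varieties, where the abelian variety is allowed to vary.

\begin{theorem}\label{moduli}
Let $Z\subset\cM_g$ be irreducible. Suppose that its very general member maps birationally onto a curve which generates an abelian variety of dimension $a$, with $2\le a<g$. Then
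\[
\dim Z\le g+a-1 .
\]
The bound is attained for $a=2$ and for every $a>g/2$. For $a>g/2$, equality holds precisely when $Z$ is the closure of the image of a component of the space of double covers of curves of genus $g-a$, or when $a=g-1$ and $Z$ arises in this way from covers of elliptic curves of any given degree.
\end{theorem}

The closest earlier results are due to Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}. They proved that $\End(JC)\ne\ZZ$ implies $\dim Z\le 2g-2$, and that for $g\geq 3$ equality forces $C$ to cover an elliptic curve. Ciliberto and van der Geer \cite{CG} analyzed the case $\dim Z=2g-3$; see \cite[\S4.13]{MO} for a survey. For divisors in $\cM_g$, $g\geq 3$, Hain \cite{Hain} proved that the monodromy is even profinitely open, and Luo and Watanabe \cite{LW} obtained Zariski density in positive characteristic. For curves on a fixed abelian variety, see \cite[Prop.~5.2]{Mar}. As in \cite{CGT,CG}, we start from the fact that an endomorphism produces quadratic differentials conormal to $Z$. We count these by a variant of Castelnuovo's method, and we adapt a lemma of Arbarello and Cornalba \cite{AC} to deal with base points.

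For $g\ge4$ the threshold in Theorem~\ref{main} cannot be lowered below $g+2$ (Remark~\ref{sharp}). It is therefore optimal for $g=4,5$. We do not determine the optimal threshold for $g\ge 6$.

\section{Proof of the theorems}
Let $Z\subset\cM_g$ be irreducible of dimension $n$. Choose a family of curves $\cC/S$ over a smooth irreducible variety whose moduli map $S\to Z$ is dominant and generically finite. We replace $S$ by a finite \'etale cover of a dense open subset, so that the endomorphisms of the very general Jacobian are defined over $S$. By the Torelli theorem and generic smoothness we may also assume that the period map is an immersion.

Let $C$ be the fiber over a very general point $o\in S$, and put $H=H^1(C,\CC)$ and $W=H^0(C,\Omega_C)$. The Kodaira--Spencer map identifies $T_oS$ with an $n$-dimensional subspace $T\subset H^1(C,\cT_C)$. Let $N\subset H^0(C,\Omega_C^{\otimes2})$ be its annihilator, so that $n=3g-3-\dim N$. For $V,V'\subset W$ we write $VV'$ for the span of the products; recall that $\dim VV'\ge\dim V+\dim V'-1$ if both spaces are nonzero. The derivative of the period map along $\xi\in T$ is the symmetric form $(u,v)\mapsto\langle\xi,uv\rangle$ on $W$. Hence
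\begin{equation}\label{immersion}
\text{no nonzero element of $T$ annihilates $W^2$.}
\end{equation}
Since $o$ is very general, these derivatives lie in the $(-1,1)$-part of the complexified Lie algebra of $\Hg(JC)$.

By a \emph{summand} of $H$ we mean a sum of eigenspaces of a semisimple element of $\End(JC)_\QQ$. There are countably many summands. Each summand $H_1$ extends to a sub-local system over $S$, and $W_1=H_1\cap W$ extends to a subbundle of the Hodge bundle. We decorate $W$ in the same way as $H$ throughout. Two summands $H_1,H_2$, possibly equal, satisfy
\begin{equation}\label{conormal}
H_1\perp H_2\ \Longrightarrow\ W_1W_2\subset N,
\end{equation}
where $\perp$ refers to the intersection form. Indeed, the Gauss--Manin derivative $\nabla_\xi u$ of a section $u$ of $W_1$ lies in $H_1$, and its intersection number with $v\in W_2$ is a fixed nonzero multiple of $\langle\xi,uv\rangle$.

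Let $A\subset JC$ be an abelian subvariety with $\End(A)\neq\ZZ$. Then $H^1(A,\CC)$ is a direct sum of two summands $H',H''$ of one of the following types.
\begin{itemize}
\item \emph{Orthogonal type}: $H'\perp H''$ and $W',W''\ne0$. This is obtained from the eigenspaces of a nonscalar Rosati-symmetric endomorphism, which are real and mutually orthogonal.
\item \emph{Isotropic type}: $H'$ and $H''$ are isotropic. If all symmetric endomorphisms are scalar, there is a nonzero skew one. Its square is a negative scalar, and we take its two eigenspaces.
\end{itemize}

We first show that $T$ contains no deformation concentrated at the base points of a summand, unless that summand comes from a quotient curve. This is our version of the lemma of Arbarello and Cornalba.

\begin{lemma}\label{basepoints}
Let $H_1$ be a summand with $a=\dim W_1\ge2$ and let $R$ be the base divisor of $W_1$. Assume one of the following:
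\begin{itemize}
\item[(a)] $W_1\not\subset\pi^*H^0(D,\Omega_D)$ for every proper quotient $\pi\colon C\to D$;
\item[(b)] $H_1=\psi^*H^1(A,\CC)$, where $\psi\colon C\to A$ is birational onto a curve generating the abelian variety $A$.
\end{itemize}
Then $T\to H^1(C,\cT_C(R))$ is injective. Equivalently, $N\to H^0(\Omega_C^{\otimes2}|_R)$ is onto.
\end{lemma}

\begin{proof}
As $a\ge2$, we have $\deg R<2g-2$, so the two assertions are Serre dual to each other. Since $o$ is very general, the base divisors $R_t$ form a relative divisor $\cR$ near $o$, and the kernels of $T_tS\to H^1(C_t,\cT_{C_t}(R_t))$ form a vector bundle. Suppose that this bundle is nonzero. Let $\Delta$ be a small disc through $o$ which is everywhere tangent to it, with coordinate $t$. The obstruction to lifting $\partial/\partial t$ to $\cC_\Delta$ then vanishes in $H^1(\cC_\Delta,\cT_{\cC_\Delta/\Delta}(\cR))$. So there is a meromorphic lift $X$ which is locally of the form $\partial/\partial t+v\,\partial/\partial z$, with the poles of $v$ bounded by $\cR$.

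A section $u=f\,dz$ of $W_1$ over $\Delta$ has a unique lift to a $1$-form on $\cC_\Delta$ annihilating $X$, namely $\tilde u=f\,dz-fv\,dt$. This form is holomorphic, because $u$ vanishes on $\cR$. Thus $d\tilde u=dt\wedge u'$ for a holomorphic relative form $u'$, whose class is $\nabla_{\partial/\partial t}u$. This class lies in $H_1\cap W=W_1$. Hence $W_1$ has a basis $u_1,\dots,u_a$ of flat sections over $\Delta$, and the forms $\tilde u_i$ are closed.

Near a general point of $C$ write $\tilde u_i=dx_i$. Then $(x_1,t)$ are coordinates in which $X=\partial/\partial t$, and therefore $x_i=F_i(x_1)$ with $F_i$ independent of $t$. We claim that $C_t$ maps onto $C$ for all small $t$.

In case (a), let $K_t\subset\CC(C_t)$ be the field generated by the functions $u_i/u_1$ and their iterated derivatives under $y\mapsto dy/u_1$. It is isomorphic to the field generated by the derivatives $F_i^{(m)}$, $m\ge1$, so up to isomorphism it does not depend on $t$. It contains the nonconstant function $y=u_2/u_1$. As $u_1=dy/(dy/u_1)$, all $u_i$ are pulled back from the curve with function field $K_t$. By (a) we have $K_o=\CC(C)$, and the claim follows.

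In case (b), the $u_i$ have constant periods, so integrating them gives maps $C_t\to A$. After a translation, the image of each contains the arc $x\mapsto(x,F_2(x),\dots,F_a(x))$. These images thus coincide with $\psi(C)$, whose normalization is $C$. This again proves the claim.

A nonconstant map between curves of the same genus $g\ge2$ is an isomorphism. So $C_t\cong C$ for all small $t$, which is impossible because the period map is an immersion.
\end{proof}

The next lemma concerns a single curve. For a space $V$ of sections of a line bundle and an effective divisor $E$, we write $V(-E)$ for the sections vanishing on $E$, and $V|_E=V/V(-E)$.

\begin{lemma}\label{count}
Let $C$ be any nonhyperelliptic curve of genus $g$ and let $W=H^0(C,\Omega_C)=W_1\oplus W_2$, with $\dim W_1=a\ge2$ and $\dim W_2=b\ge1$. Let $R$ be the base divisor of $W_1$, and let $N\subset H^0(C,\Omega_C^{\otimes2})$ be a subspace which maps onto $H^0(\Omega_C^{\otimes2}|_R)$.
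\begin{enumerate}
\item If $a\le b$ and $W_1W_2\subset N$, then $\dim N\ge g+b-2$.
\item If $a\ge b$ and $W_1^2+W_2^2\subset N$, then $\dim N\ge g+a-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=\deg R$. Let $\varphi\colon C\to C'\subset\PP^{a-1}$ be the map defined by $W_1$ onto its image, let $k$ be its degree, and let $\delta=\deg C'$. Then
\[
k\delta=2g-2-r,\qquad \delta\ge a-1.
\]
A general $s\in W_1$ has divisor $R+\Gamma$, where $\Gamma=F_1+\dots+F_\delta$ is a sum of distinct reduced fibers of $\varphi$, disjoint from $R$. Put $b'=\dim W_2|_\Gamma$. Since $W(-\Gamma-R)=\CC s$, the space $W_2(-\Gamma)$ restricts injectively to $R$. In particular $b-b'\le r$.

By the general position theorem \cite[Ch.~III, \S1]{ACGH}, any $a-1$ of the points $\varphi(F_j)$ are linearly independent, and the monodromy permutes these $\delta$ points through the full symmetric group as $s$ varies. We record four consequences, in which $F$ is any one of the $F_j$.
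\begin{itemize}
\item[(A)] Given at most $a-2$ other fibers $F_j$, some form in $W_1$ vanishes on them and is nowhere zero on $F$.
\item[(B)] The forms in $W_2$ vanishing on $i-1$ other fibers $F_j$ restrict on $F$ to a space whose dimension $\rho_i$ depends only on $i$. We have $\rho_1\ge\dots\ge\rho_\delta$ and $\sum\rho_i=b'$. Put $\rho=\rho_1\geq 1$.
\item[(C)] If $i\le a-1$ and $\rho_i>0$, then the space in (B) contains an element which is nowhere zero on $F$. Indeed, the $i$ fibers involved lie over a general point of $(C')^i$, and a nonzero space of forms has only finitely many base points.
\item[(D)] If $\delta\ge2$, then $(k+1)/2\le\dim W|_F\le\rho+1$. The upper bound holds because $\dim W_1|_F=1$. For the lower bound, $\dim W|_F=k+1-h^0(F)$ by Riemann--Roch. The divisor $F$ is special, nonzero and not canonical, so Clifford's theorem gives $2(h^0(F)-1)\le k-1$.
\end{itemize}
For $V\subset H^0(C,\Omega_C^{\otimes2})$ put $p_j=\dim V(-F_1-\dots-F_{j-1})|_{F_j}$, so that $\dim V|_\Gamma=\sum_{j=1}^\delta p_j$. We estimate $p_j$ by dividing $F_1,\dots,F_{j-1}$ into two groups and multiplying forms which vanish on the respective groups.

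\smallskip
\emph{Proof of} (i). Take $V=W_1W_2\subset N(-R)$. The filtration $N\supset N(-R)\supset N(-R-\Gamma)\supset sW_2$ gives $\dim N\ge r+\dim V|_\Gamma+b$. So it suffices to prove that
\begin{equation}\label{goal}
\dim V|_\Gamma\ge g-2-r.
\end{equation}
By (A) and (B) we have $p_j\ge\rho$ for $j\le a-2$ and $p_j\ge\rho_{j-a+2}$ for $j\ge a-1$. Hence
\[
\dim V|_\Gamma\ \ge\ (a-2)\rho+\sum_{i=1}^{\delta-a+2}\rho_i\ =\ b'+\sum_{i=\delta-a+3}^{\delta}(\rho-\rho_i).
\]
If all $a-2$ terms of the last sum are positive, this is at least $b'+a-2\ge g-2-r$, as required. Otherwise $a\ge3$ and $\rho_i=\rho$ for $i\le\delta-a+3$, so that $\dim V|_\Gamma\ge\delta\rho$. By (D) we have $k\le2\rho+1$. If $k\le2\rho$, then $\delta\rho\ge g-1-r/2$ and \eqref{goal} holds.

It remains to treat $k=2\rho+1$. Here $\delta\rho=g-1-(r+\delta)/2$, so we need $\delta\le r+2$. Equality holds throughout (D), whence $h^0(F)=\rho+1$ and $W_1|_F\cap W_2|_F=0$.

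Suppose that $\rho\ge2$. The system $|F|$ maps $C$ onto a curve of degree at least $\rho$ in $\PP^\rho$. This map cannot have degree at least $3$, because $3\rho>k$. It cannot have degree $2$, because the image would be rational. So it is birational, and Castelnuovo's bound gives $g\le\max(6,\rho+3)$. From $(2\rho+1)\delta\le2g-2$ we then get $\delta\le2$.

Suppose that $\rho=1$. As $g\ge2a\ge6$, the general fibers of $\varphi$ all belong to the unique $g^1_3$ on $C$, so $C'$ is rational. There is then a $(\delta+1)$-dimensional space of forms $u\in W$ with $u/s\in\CC(C')$. The $W_2$-component of such a form vanishes on every general fiber $F$, because $W_1|_F\cap W_2|_F=0$. Thus $u\in W_1$, and $\delta\le a-1<g/2$. It follows that $r+2=2g-3\delta>\delta$.

\smallskip
\emph{Proof of} (ii). Take $V=W_1^2+W_2^2$. Since $W$ has no base points, a general $w\in W_2$ is nowhere zero on $R$. So $wW_2(-\Gamma)\subset N(-\Gamma)$ restricts injectively to $R$. The filtration $N\supset N(-\Gamma)\supset N(-\Gamma-R)\supset sW_1$ gives $\dim N\ge\dim V|_\Gamma+(b-b')+a$. We are therefore done whenever
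\begin{equation}\label{goal2}
\dim V|_\Gamma\ge a+b'-2.
\end{equation}
By (A) we have $p_j\ge1$ for $j\le\min(\delta,2a-3)$. By (C) we have $p_{i+l-1}\ge\rho_l$ whenever $i\le a-1$, $\rho_i>0$ and $i+l-1\le\delta$.

Suppose that $\rho\ge2$. Let $J$ be the number of indices with $\rho_i\ge1$ and let $J'\geq1$ be the number with $\rho_i\ge2$. Then $J+J'-1\le b'-1\le a-1\le\delta$. Taking $l=1$ gives $p_j\ge\rho$ for $j\le J$. Taking $i=J$ gives $p_j\ge2$ for $J<j\le J+J'-1$. Summing over $j\le a-1$, we find
\[
\dim V|_\Gamma\ge(a-1)+(\rho-1)J+(J'-1).
\]
Since $b'\le(\rho-1)J'+J\le(\rho-1)J+J'$, this proves \eqref{goal2}.

Suppose that $\rho=1$. Then $p_j\ge1$ for all $j\le\min(\delta,a+b'-2)$. The only case not covered by (A) is $b'=a$ and $j=2a-2$, and there we take $i=a-1$ and $l=a$. So \eqref{goal2} holds unless $\delta<a+b'-2$. In that case $\delta\le2a-3$, and $\delta\geq2$ because $\delta=1$ would force $a=2$ and $b'=1$. By (D) we have $k\le3$.

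If $k\le2$, we use $\dim W_1^2|_\Gamma=\delta$, which follows from (A). The filtration $N\supset N(-R)\supset N(-R-\Gamma)\supset sW_1$ gives $\dim N\ge r+\delta+a\ge g-1+a$.

If $k=3$, put $K=\CC(C')$. Then $W_1\subset Ks$ and $W_2\subset Kw$, and $w/s\notin K$ by (D). As $\CC(C)$ has degree $3$ over $K$, also $(w/s)^2\notin K$. Hence $W_1^2\cap W_2^2=0$, and $\dim N\ge(2a-1)+(2b-1)\ge g+a-2$.
\end{proof}

We return to the very general member $C$ of $Z$.

\begin{corollary}\label{bounds}
Let $H=H_1\oplus H_2$ be a decomposition into summands, with $\dim W_1=a$ and $\dim W_2=b$.
\begin{enumerate}
\item If it is of orthogonal type, $2\le a\le b$, and $H_1$ satisfies {\rm(a)} or {\rm(b)} of Lemma~\ref{basepoints}, then $n\le g+a-1$.
\item If it is of isotropic type and $a\ge b$, then $n\le g+b-1$.
\end{enumerate}
In both cases $n<\lfloor3g/2\rfloor$.
\end{corollary}

\begin{proof}
By \eqref{conormal}, $N$ contains $W_1W_2$ in case (i) and $W_1^2+W_2^2$ in case (ii). If $b=0$, then $n=0$ by \eqref{immersion}, so let $b\ge1$. In either case $\dim(N\cap W^2)\ge g-1$. If $C$ is hyperelliptic, then $\dim W^2=2g-1$ and \eqref{immersion} gives $n\le g$.

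If $C$ is not hyperelliptic, we apply Lemma~\ref{count}. Its hypothesis on $R$ holds in case (i) by Lemma~\ref{basepoints}. In case (ii), an element of $T$ which maps to zero in $H^1(C,\cT_C(R))$ annihilates $W_1W$. It also annihilates $W_2^2$, so it is zero by \eqref{immersion}. Thus the hypothesis holds in this case too.
\end{proof}

To pass from endomorphisms to Hodge groups we need the following estimate.

\begin{lemma}\label{hodge}
Let $A$ be an abelian variety with $\End(A)=\ZZ$ and $\Hg(A)\ne\Sp(H^1(A,\QQ))$, and let $\gfrak$ be the complexified Lie algebra of $\Hg(A)$. Then every nonzero $x\in\gfrak^{-1,1}$, viewed as an endomorphism of $H^1(A,\CC)$, satisfies $\dim\gfrak^{-1,1}\le\frac54\rk x$.
\end{lemma}

\begin{proof}
Since $\End(A)=\ZZ$, the Lie algebra $\gfrak$ is semisimple and $V=H^1(A,\CC)$ is irreducible. Write $\gfrak=\gfrak_1\oplus\dots\oplus\gfrak_m$ with simple factors, and accordingly $V=V_1\otimes\dots\otimes V_m$. The element $\mu\in\gfrak$ defining the Hodge decomposition has only two eigenvalues on $V$, so it lies in a single factor, say $\gfrak_1$. By the minimality of the Hodge group, $\operatorname{Gal}(\overline\QQ/\QQ)$ permutes the factors transitively. Hence the $V_i$ have the same dimension $v$, and they are all symplectic or all orthogonal. As $V$ is symplectic, they are symplectic and $m$ is odd. If $m\ge3$, then
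\[
\dim\gfrak^{-1,1}\le v(v+2)/8\le v^{m-1}\le\rk x.
\]

For $m=1$ we use the classification of irreducible representations of simple Lie algebras on which a semisimple element $\mu$ has exactly two eigenvalues (\cite[1.3.9]{Del}, \cite[Table~4.2]{Pink}). Apart from the standard representation of $\mathfrak{sp}(V)$, the symplectic ones are the following.
\begin{itemize}
\item The representation $\wedge^k\CC^{2k}$ of $\mathfrak{sl}_{2k}$, with $k\ge3$ odd and with $\mu$ having eigenvalues of multiplicities $1$ and $2k-1$ on $\CC^{2k}$. Here $\dim\gfrak^{-1,1}=2k-1$, and a root vector has rank $\binom{2k-2}{k-1}$.
\item A spin or half-spin representation of $\mathfrak{so}_q$, with $q\ge11$, $q\equiv3,4,5\pmod 8$, and with $\mu$ of rank $2$ on $\CC^q$. Here $\dim\gfrak^{-1,1}=q-2$, and a long root vector has rank $2^{\lfloor(q-1)/2\rfloor-2}$.
\end{itemize}
In each case the inequality holds for a long root vector. The closure of every nonzero nilpotent orbit contains these vectors, so their rank is at most $\rk x$.
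\end{proof}

We also use that $\Mon(Z)$ is a normal subgroup of $\Hg(JC)$ \cite[Thm.~1]{And}. By the theorem of the fixed part, it acts nontrivially on the cohomology of any factor of $JC$ whose period map is nonconstant.

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(i)}]
As $C$ has no proper quotient, condition (a) of Lemma~\ref{basepoints} holds for every summand. If $JC$ is not simple, it has a factor of dimension $a\le g/2$. We have $a\ge2$, since $C$ covers no elliptic curve. This contradicts Corollary~\ref{bounds}\,(i). So $JC$ is simple.

A nonscalar symmetric endomorphism would generate a totally real field of degree $e\ge2$, and its eigenspaces on $W$ would all have dimension $g/e$. If $g/e\ge2$, then Corollary~\ref{bounds}\,(i), applied to one eigenspace and the sum of the others, gives a contradiction. If $g=e$, then by \eqref{conormal} the elements of $T$ are simultaneously diagonal forms on $W$, so $n\le g$ by \eqref{immersion}. This is again a contradiction. Decompositions of isotropic type are excluded by Corollary~\ref{bounds}\,(ii). Hence $\End(JC)=\ZZ$.

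If $\Hg(JC)$ were not the full symplectic group, Lemma~\ref{hodge} would give $n\le 5g/4<\lfloor3g/2\rfloor$. Finally, $\Mon(Z)$ is a nontrivial connected normal subgroup of the symplectic group, so it is the whole group.
\end{proof}

We now assume that $n\ge\lfloor3g/2\rfloor$ and that $C$ has a proper quotient. Choose one, $\pi\colon C\to D$, with the genus $h$ of $D$ maximal and, subject to this, with the degree $d$ minimal. Let $P$ be its Prym variety and write $H=H_D\oplus H_P$ for the resulting orthogonal decomposition. Covers of a given numerical type form an algebraic family, and there are countably many types. Since $o$ is very general, $\pi$ therefore extends over a neighborhood of $o$ to a family of covers with constant ramification indices.

Let $\Sigma$ be the set of simple ramification points of $\pi$. Put $r_1=|\Sigma|$, and let $r_2$ be the number of other ramification points. The ramification divisor has degree
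\[
r=2g-2-d(2h-2)\ge r_1+2r_2 .
\]
At a ramification point $p$ of index $e_p$ choose a coordinate $z_p$ in which $\pi$ is $z_p\mapsto z_p^{e_p}$. Define
\[
\kappa\colon\CC^{r_1+r_2}\to H^1(C,\cT_C)
\]
by sending $(c_p)$ to the class of the principal parts $c_pz_p^{1-e_p}\partial/\partial z_p$. For a vector $(c_p)\in\CC^\Sigma$, this class pairs with a quadratic differential $q$ to give $\sum c_pq(p)$. It is nonzero if $(c_p)$ is nonzero and has fewer than $2g-2$ nonzero entries.

\begin{lemma}\label{branch}
We have $n\le3(h-1)+r$. Moreover, the subspace $U=\kappa^{-1}(T)\cap\CC^\Sigma$ has codimension $c$ in $\CC^\Sigma$, where
\begin{equation}\label{quarter}
r_1\ge4(c+1).
\end{equation}
In particular $\pi$ is ramified and $h<g/2$.
\end{lemma}

\begin{proof}
Let $T_0\subset T$ be the kernel of the Kodaira--Spencer map $T\to H^1(D,\cT_D)$ of the family of quotients. A vector in $T_0$ lifts to a vector field along $D$. Near $p$ the family of covers has the form $z\mapsto z^{e_p}+\lambda(t)$. So this field pulls back to a meromorphic lift along $C$ whose principal part at $p$ is a multiple of $z_p^{1-e_p}\partial/\partial z_p$. Hence $T_0$ lies in the image of $\kappa$.

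If $h\ge2$, then $\dim T_0\ge n-3(h-1)$ and $\kappa$ is injective. If $h=1$, then $\dim T_0\ge n-1$, and the kernel of $\kappa$ is the line given by the pullback of a constant vector field on $D$. In both cases $\dim\kappa^{-1}(T)\ge n-3(h-1)$. This gives the first assertion, as well as $c\le r_1+r_2+3(h-1)-n$. On the other hand,
\[
n\ge\tfrac34(2g-2)+1\ge\tfrac34(r_1+2r_2)+3(h-1)+1 .
\]
Thus $c\le r_1/4-1$. Finally $r\ge4$, so $2g-2\ge4(h-1)+4$.
\end{proof}

\begin{lemma}\label{prym}
We have $\End(P)=\ZZ$.
\end{lemma}

\begin{proof}
The forms in $W_D$ vanish on $\Sigma$. As $W_D\neq0$, every subset $E\subset\Sigma$ is a special divisor, and Clifford's theorem gives
\begin{equation}\label{clifford}
\dim W_P|_E=\dim W|_E=|E|+1-h^0(E)\ge|E|/2 .
\end{equation}
The annihilator $U^\perp\subset H^0(\Omega_C^{\otimes2}|_\Sigma)$ has dimension $c$ and contains $N|_\Sigma$. Suppose that $\End(P)\ne\ZZ$, and let $H_P=H'\oplus H''$ be a decomposition of one of the two types.

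In the isotropic case we may assume by \eqref{clifford} that $\dim W'|_\Sigma\ge r_1/4$. Multiplication by a general element of $W'$ is injective on $W'|_\Sigma$, and $(W')^2\subset N$. So $c\ge r_1/4$, contradicting \eqref{quarter}.

In the orthogonal case write $\Sigma=\Sigma_0\sqcup\Sigma'\sqcup\Sigma''$, where $\Sigma'$ and $\Sigma''$ consist of the base points of $W'$ and $W''$ respectively. These two sets are disjoint because $W$ has no base points. The subspace $(W'W'')|_\Sigma\subset U^\perp$ is supported on $\Sigma_0$. Each of $W'$ and $W''$ contains a form which is nowhere zero on $\Sigma_0$. So by \eqref{clifford} this subspace has dimension at least
\[
\max\bigl(\dim W'|_{\Sigma_0},\dim W''|_{\Sigma_0}\bigr)\ge|\Sigma_0|/4 .
\]
The restriction of $U^\perp$ to $\Sigma'\cup\Sigma''$ therefore has dimension at most
\[
c-|\Sigma_0|/4<(|\Sigma'|+|\Sigma''|)/4 .
\]
We may assume that $|\Sigma'|\ge|\Sigma''|$. Then $U^\perp$ does not map onto $H^0(\Omega_C^{\otimes2}|_{\Sigma'})$, so $U$ contains a nonzero vector supported on $\Sigma'$.

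Let $R'$ be the base divisor of $W_D\oplus W'$. It contains $\Sigma'$ and has degree less than $2g-2$. The image of our vector under $\kappa$ is thus a nonzero element of $T$ which vanishes in $H^1(C,\cT_C(R'))$. By Lemma~\ref{basepoints}, applied to the summand $H_D\oplus H'$, the space $W_D\oplus W'$ is pulled back from a proper quotient of $C$. That quotient has genus greater than $h$, contrary to the choice of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(ii)} and {\rm(iii)}]
The elements of $\kappa(U)$ annihilate $W_DW$. By \eqref{immersion}, $\kappa(U)$ therefore embeds in the $(-1,1)$-part of the Lie algebra of $\Hg(JC)$, as a space of endomorphisms acting trivially on $H_D$. By \eqref{quarter} its dimension is at least $r_1-c-1\ge3(c+1)$. The space $U$ contains a nonzero vector with at most $c+1<2g-2$ nonzero entries, and this vector gives a nonzero endomorphism of rank at most $c+1$. Lemmas~\ref{hodge} and \ref{prym} now show that $\Hg(P)=\Sp(H^1(P,\QQ))$.

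The group $\Hg(JC)\subset\Hg(JD)\times\Hg(P)$ maps onto both factors. Its Lie algebra meets that of the second factor in an ideal, which is nonzero because it contains $\kappa(U)$. So $\Hg(JC)$ is the full product. The normal subgroup $\Mon(Z)$ projects nontrivially to the second factor, and hence contains it.

Next we show that $\pi_*\colon H_1(C,\ZZ)\to H_1(D,\ZZ)$ is onto. Otherwise $\pi$ factors through a nontrivial \'etale cover $\tilde D\to D$. Since $\pi$ is ramified, $C\to\tilde D$ is a proper quotient. It has larger genus, or the same genus and smaller degree, contrary to the choice of $\pi$. It follows that $P$ is the entire kernel of $JC\to JD$. Now let $\pi'\colon C\to D'$ be any proper quotient. Since $P$ is simple and $\dim P>h\ge g(D')$, the map $JC\to JD'$ vanishes on $P$, and so factors through $JD$. Thus $\pi'$ is constant on the fibers of $\pi$. This proves (ii).

Let $Z\neq\cM_g$ be a Hodge locus. By (i), we are in the situation of (ii). Let $Y\subseteq\cM_h$ be maximal among the irreducible subvarieties which contain our family of quotients $D$ and have a generic Hodge group of the same dimension. Then $Y$ is a Hodge locus. Our family of covers lies in an irreducible component of the space of degree $d$ covers of curves in $Y$. Let $Z'\supset Z$ be the closure of the image of this component in $\cM_g$. The generic Hodge group of $Z'$ has dimension at most $\dim\Hg(JD)+\dim\Sp_{2g-2h}=\dim\Hg(JC)$. Hence $Z'=Z$.
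\end{proof}

\begin{proof}[Proof of Theorem~\ref{moduli}]
For $a\le g/2$ the inequality is Corollary~\ref{bounds}\,(i), with hypothesis (b). Its sharpness for $a=2$ is shown in Remark~\ref{sharp}.

Let $a>g/2$ and suppose that $n\ge g+a-1$. Then $n\ge\lfloor3g/2\rfloor$ and $JC$ is not simple, so Theorem~\ref{main}\,(ii) applies. Since $h<g/2<a$, the given $a$-dimensional quotient of $JC$ has $P$ as an isogeny factor. Hence $a\ge g-h$, and Lemma~\ref{branch} gives
\[
n\le3(h-1)+r=2g-2-(2d-3)(h-1)\le2g-1-h\le g+a-1 .
\]
So equality holds throughout. This means that $h=g-a$, that $d=2$ or $h=1$, and that $Z$ has the dimension $3(h-1)+r$ of the locus of all such covers.

Conversely, each component of the loci in the statement has dimension $g+a-1\geq\lfloor 3g/2\rfloor$. For its very general member $C\to D$, the map $C\to JC/\pi^*JD$ is birational onto its image. Indeed, the normalization of the image has genus at least $a>g/2$, so by Theorem~\ref{main} it is not a proper quotient.
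\end{proof}

\begin{remark}\label{sharp}
Let $(A,L)$ be a very general polarized abelian surface of type $(1,g-1)$, with $g\geq3$, and let $C\in|L|$ be very general. Then $C$ has genus $g$. It admits only countably many maps to abelian surfaces up to translation and isomorphism, and only finitely many of its translates lie in $|L|$. So these curves depend on $3+(g-2)=g+1$ moduli, and Theorem~\ref{moduli} is sharp for $a=2$.

For $g\ge4$ the conclusion of Theorem~\ref{main} fails for this family. Since $JC$ is not simple, only (ii) could hold. In that case $P$ would be simple of dimension greater than $2$, and would map trivially to $A$. The differences of points in a fiber of $\pi$ would then lie in a finite subgroup of $A$, so $C$ would be invariant under a nontrivial translation. This is not so for a general member of $|L|$.
\end{remark}

The value $g+2$ is also the one at which quadrics of low rank appear. Suppose that $n\ge g+2$ and that $H=H_1\oplus H_2$ is of orthogonal type, with $\dim W_1,\dim W_2\ge2$. Then $\dim W_1W_2\le2g-5$, while the tensors of rank at most $2$ form a subvariety of dimension $2g-5$ in $\PP(W_1\otimes W_2)$. Hence the canonical curve lies on a quadric $u_1v_2=u_2v_1$ of rank $4$, with $u_i\in W_1$ and $v_i\in W_2$. This leads back to the deformation problem of \cite{BL1}, and to the following question.

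\begin{question}
Does Theorem~\ref{main}\,{\rm(i)} hold for every irreducible $Z\subset\cM_g$ of dimension at least $g+2$?
\end{question}

\begin{thebibliography}{99}
\bibitem{And} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.
\bibitem{AC} E.~Arbarello, M.~Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. 56 (1981), 1--38.
\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, \emph{Geometry of algebraic curves}, Vol.~I, Grundlehren Math. Wiss. 267, Springer, 1985.
\bibitem{BL1} M.~Boggi, E.~Looijenga, \emph{Deforming a canonical curve inside a quadric}, arXiv preprint, 2017.
\bibitem{BL2} M.~Boggi, E.~Looijenga, \emph{Curves with prescribed symmetry and associated representations of mapping class groups}, Math. Ann. 381 (2021), 1511--1535.
\bibitem{CG} C.~Ciliberto, G.~van der Geer, \emph{Subvarieties of the moduli space of curves parametrizing Jacobians with non-trivial endomorphisms}, Amer. J. Math. 114 (1992), 551--570.
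\bibitem{CGT} C.~Ciliberto, G.~van der Geer, M.~Teixidor i Bigas, \emph{On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. 1 (1992), 215--229.
\bibitem{Del} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979), 247--289.
\bibitem{Hain} R.~Hain, \emph{Monodromy of codimension-one sub-families of universal curves}, arXiv:1006.3785.
\bibitem{LW} M.~Luo, T.~Watanabe, \emph{Monodromy of divisors in moduli spaces of curves in positive characteristic}, arXiv:2611.36544.
\bibitem{Mar} V.~O.~Marcucci, \emph{On the genus of curves in a Jacobian variety}, arXiv:1102.4314.
\bibitem{MO} B.~Moonen, F.~Oort, \emph{The Torelli locus and special subvarieties}, arXiv:1112.0933.
\bibitem{Pink} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. 495 (1998), 187--237.
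\end{thebibliography}
\end{document}
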